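\documentclass[leqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{eg}[subsection]{Example}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\KH}{KH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
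\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator*{\colim}{colim}

\title{A Chevalley--Warning theorem for nonarchimedean analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed subscheme of $\PP^N$ defined by equations whose degrees add up to at most $N$ has contractible Berkovich analytification. The subscheme may be singular or reducible, and the ground field is any nonarchimedean field, of any characteristic and residue characteristic. In particular, every strictly semistable degeneration of a Fano complete intersection has contractible dual complex. The proof uses neither resolution of singularities nor the minimal model program. It combines a retraction from a space of quasimaps, negative $K$-theory of models, and a pole of Givental's $q$-hypergeometric series modulo a prime. Applications include families, sublevel sets of polynomials, and tropicalizations.
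\end{abstract}

\maketitle

\section{Introduction}

By theorems of Berkovich \cite{Ber99} and Hrushovski--Loeser \cite{HL}, the analytification of a projective variety over a nonarchimedean field has the homotopy type of a finite complex. This complex is usually approached through a semistable model or through a tropicalization, and for curves the two approaches were matched precisely by Baker, Payne, and Rabinoff \cite{BPR}. Plane curves already show a threshold in the degree. The analytification of a conic is a tree, while that of a cubic can contain a loop, which is visible with its correct length in a suitable tropicalization \cite[\S6]{BPR}. In this paper we locate the threshold in every dimension and codimension. It is the one in the Chevalley--Warning theorem on zeros of polynomials over finite fields.

\medskip

Let $K$ be a field that is complete for a nonarchimedean absolute value, possibly the trivial one. We say that a closed subscheme $X\subset\PP^N_K$ has \emph{low degree} if it is the zero scheme of homogeneous polynomials $F_1,\dots,F_r$ of degrees $d_1,\dots,d_r\geq 1$ with
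\[
d_1+\dots+d_r\leq N.
\]

\begin{thm}\label{thm:main}
If $X\subset\PP^N_K$ has low degree, then $X^\an$ is contractible.
\end{thm}

\noindent The scheme $X$ need not be reduced, irreducible, or of the expected dimension, and $K$ need not be algebraically closed. The bound on the degrees is sharp; see Example~\ref{eg:sharp}. A smooth complete intersection of positive dimension has low degree exactly when it is Fano, so we obtain the following statement about degenerations, in equal and in mixed characteristic.

\begin{cor}\label{cor:dual}
Suppose that $K$ is nontrivially valued, and let $X$ be a smooth Fano complete intersection in $\PP^N_K$. Then the dual complex of every proper strictly semistable model of $X$ is contractible.
\end{cor}

Because Theorem~\ref{thm:main} allows arbitrary singularities and arbitrary ground fields, it applies to every fiber of a family. This gives a relative version, and also a version for inequalities in place of equations.

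\begin{thm}\label{thm:families}
Let $Y$ be a quasiprojective $K$-scheme, and let $X$ be a closed subscheme of a projective bundle over $Y$ whose fiber over each point of $Y$ has low degree. Then $X^\an\to Y^\an$ is a homotopy equivalence.
\end{thm}

\begin{thm}\label{thm:tubes}
Let $F_1,\dots,F_r$ be forms on $\PP^N_K$ of degrees $d_i\geq1$ with $\sum d_i\leq N$, and let $\epsilon_1,\dots,\epsilon_r>0$. Then the set
\[
\big\{x\in(\PP^N)^\an\ :\ |F_i(x)|\leq\epsilon_i\max\nolimits_a|x_a|^{d_i}\text{ for all }i\big\}
\]
is contractible.
\end{thm}

\noindent For tropicalizations the consequence is that the loop of the tropical cubic has no analogue in low degree, in any toric embedding: a cycle that lifts to the analytification must be null-homotopic in the tropicalization. See Corollary~\ref{cor:trop}.

\medskip

The closest earlier results are in residue characteristic zero. De Fernex, Koll\'ar, and Xu \cite{dFKX} proved that degenerations of complex rationally connected varieties have contractible dual complexes, and Brown and Foster \cite{BF} proved that smooth projective rationally connected varieties over $\CC(\!(t)\!)$ have contractible analytifications. Burke \cite{Bur} recently extended dual complexes to arbitrary complex varieties and proved a rigidity theorem for rationally connected fibrations. Applied to the universal family, it shows that a complex variety of low degree has contractible dual complex. These arguments use resolution of singularities and the minimal model program on the total space of a degeneration. Neither tool is available in positive or mixed characteristic in the generality required.

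The difficulty in Theorem~\ref{thm:main} lies in the torsion of $H^*(X^\an,\ZZ)$, which the usual geometric arguments do not control. The Lefschetz hyperplane theorem fails for analytifications with integer coefficients \cite{Pay}. A decomposition of the diagonal of a Fano complete intersection generally exists only after multiplication by an integer \cite{CL}. The natural motivic form of the Chevalley--Warning theorem, in the Grothendieck ring of varieties, is false \cite{Huh}.

\medskip

Our proof rests on a feature of analytic spaces that schemes do not have. A quasimap to $X$, that is, a nonzero solution $f(z)$ of the equations $F_i=0$ in polynomials of degree at most $e$, can be evaluated at the Gauss point of the $z$-line. This evaluation is continuous on the whole analytic space of quasimaps, including those with base points. We use it to pull back a cohomology class $\alpha$ from $X^\an$, multiply by the Koszul complex of the equations on the coefficients of $f$, and restrict to the fixed loci of the rotation $z\mapsto qz$. Informally, the outcome is that $\alpha$ times
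\begin{equation}\label{eq:I}
I_e(q)=\frac{\prod_{i=1}^r\prod_{m=1}^{d_ie}(1-q^m)}{\prod_{j=1}^e(1-q^j)^{N+1}}
\end{equation}
has no pole at $q=1$. Over $\CC$ the order of this pole is about $(N+1-\sum d_i)e$, but its leading coefficient is useless for torsion classes. Modulo a prime $\ell$ all roots of unity of $\ell$-power order collide with $1$, and we show that $I_e$ still has a pole there when $e$ is a large power of $\ell$. Hence $\alpha$ vanishes modulo every prime.

Localization on quasimap spaces is due to Givental \cite{Giv}, and \eqref{eq:I} is a coefficient of the $K$-theoretic $I$-function of Givental--Tonita \cite{GT}. The product of $\alpha$ with the Koszul complex is formed in a homotopy invariant variant of the continuous $K$-theory of Morrow and Kerz--Saito--Tamme \cite{Mor,KST}. The link between negative continuous $K$-groups and the cohomology of Berkovich spaces, through Zariski--Riemann spaces, is due to Kerz and Dahlhausen; see \cite{Dah}. We construct the variant that we need directly, and we use no result from quantum $K$-theory.

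\medskip

The method depends on having global equations for the space of quasimaps. It does not prove contractibility for all rationally connected varieties in positive characteristic.

\section{Basic notions and examples}\label{sec:basic}

This section collects the topological facts that we use and shows that the degree bound cannot be improved.

\subsection{Analytification}\label{par:an}
For a $K$-scheme $Y$ of finite type, $Y^\an$ denotes its Berkovich analytification \cite{Ber90}, and $\cH(y)$ is the completed residue field at $y\in Y^\an$. For a morphism $X\to Y$, the fiber of $X^\an\to Y^\an$ over $y$ is the analytification of $X\times_Y\Spec\cH(y)$. We need three general results.
\begin{enumerate}
\item If $Y$ is quasiprojective, then $Y^\an$ is locally contractible and has the homotopy type of a finite simplicial complex. The same holds for its semialgebraic subsets, defined by finitely many inequalities $|f|\leq c|g|$ with $c$ real \cite[Theorems 14.2.1 and 14.4.1]{HL}.
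\item A connected normal analytic space remains connected after a nowhere dense closed analytic subset is removed. This follows from the Riemann extension theorem \cite[\S3.3]{Ber90}.
\item If $L/K$ is finite Galois, then $Y^\an=Y_L^\an/\Gal(L/K)$. If $C$ is the completed algebraic closure of $K$, then $Y_C^\an$ is the inverse limit of the spaces $Y_L^\an$ \cite[\S1.3]{Ber90}.
\end{enumerate}
Cohomology always means sheaf cohomology. It is homotopy invariant for locally constant coefficients, so for the spaces in (1) it agrees with singular cohomology.

\subsection{Coverings}\label{par:coverings}
We regard Galois coverings as torsors under discrete groups. In a locally compact Hausdorff space, a torsor over a compact subset extends to a neighborhood of that subset, and so does a trivialization of a given torsor.

\begin{lem}\label{lem:proper}
Let $p:T\to T'$ be a proper surjective map of locally compact Hausdorff spaces with connected fibers.
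\begin{enumerate}
\item Pullback is an equivalence between torsors on $T'$ and torsors on $T$ that are trivial on every fiber.
\item If $T$ and $T'$ are as in \S\ref{par:an}(1) and the fibers are contractible, then $p$ is a homotopy equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
A trivialization over a fiber extends over $p^{-1}(U)$ for some open $U\subset T'$. Two trivializations over $p^{-1}(U)$ differ by a locally constant function, which descends to $U$ because the fibers are connected. This proves (1). In the situation of (2), the map $p$ is therefore bijective on $\pi_0$ and $\pi_1$. By proper base change it induces isomorphisms on cohomology with all local coefficients, so Whitehead's theorem applies.
\end{proof}

\begin{eg}\label{eg:sharp}
Let $X\subset\PP^N$ be the hypersurface $x_0x_1\cdots x_N=0$, of degree $N+1$. The coordinate hyperplanes form a finite closed cover of $X^\an$. Every proper subfamily has contractible intersection, and the whole family has empty intersection. So $X^\an$ has the cohomology of the sphere $S^{N-1}$. For a smooth example of degree $N+1$, take a plane cubic with multiplicative reduction \cite[\S6]{BPR}.
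\end{eg}

\section{Models and homotopy $K$-theory}\label{sec:K}

In this section and the next, $K$ is nontrivially valued, $R$ is its valuation ring, and $\varpi$ is a nonzero element of the maximal ideal. We attach to each projective $K$-scheme $Y$ groups $\cK^k(Y)$ that satisfy a projective bundle formula and map to $H^k(Y^\an,\ZZ)$.

\subsection{Some facts about $\KH$}\label{par:KH}
Let $\KH$ denote Weibel's homotopy $K$-theory spectrum, for quasicompact quasiseparated schemes. It has the following properties.
\begin{enumerate}
\item It satisfies Zariski descent and the projective bundle formula, commutes with filtered colimits of rings, and is invariant under quotients by nil ideals. A perfect complex on $S$ that is acyclic on a quasicompact open $U$ defines a class in $\pi_0$ of the fiber of $\KH(S)\to\KH(U)$ \cite{Wei,TT}.
\item If a ring map $A\to A'$ carries an ideal $J$ isomorphically onto an ideal of $A'$, then $\KH$ takes the square formed by $A$, $A'$, $A/J$, $A'/J$ to a pushout square \cite{Wei}.
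\item If $S'\to S$ is proper, finitely presented, and an isomorphism away from a finitely presented closed subscheme $S_0$, then $\KH$ takes the square formed by $S$, $S'$, $S_0$, $S_0\times_SS'$ to a pushout square \cite{Cis,Kha}.
\item If $V$ is a valuation ring, then $\KH_i(V)=0$ for $i<0$ and $\KH_0(V)=\ZZ$ \cite[Theorem 3.3]{KM}.
\end{enumerate}
Sheaves of spectra are understood as in \cite[\S1.3]{Lur}. We write $\Sph$ for the constant sheaf associated to the sphere spectrum, and put $\pi^k(T)=\pi_{-k}\Gamma(T,\Sph)$ for a topological space $T$. For a finite complex this is stable cohomotopy. There is a natural Hurewicz map $\pi^k(T)\to H^k(T,\ZZ)$.

\subsection{The limit of all models}\label{par:models}
Let $Y$ be a projective $K$-scheme. A \emph{model} of $Y$ is a flat projective $R$-scheme $\cY$ with generic fiber $Y$. It is finitely presented by \cite[Corollaire 3.4.7]{RG}, and we put $\cY_0=\cY\otimes_RR/\varpi$. Models form a cofiltered system, and every morphism of projective $K$-schemes extends to suitable models. Let
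\[
\fY=\varprojlim\cY,\qquad \la Y\ra=\varprojlim\cY_0 .
\]
These are spectral spaces, and $\la Y\ra$ is the closed complement of $Y$ in $\fY$. It is the Zariski--Riemann space of the rigid space associated to $Y$ \cite[Chapter II]{FK}.

Let $A$ be the local ring of $\fY$ at a point $x\in\la Y\ra$. It has no $\varpi$-torsion, and each finitely generated ideal containing a power of $\varpi$ is principal, since blowing up such an ideal gives another model. Put $J=\bigcap_n\varpi^nA$. An element of $A$ outside $J$ then divides a power of $\varpi$. It follows that $A[1/\varpi]$ is local with maximal ideal $J$, and that $V=A/J$ is a valuation ring with fraction field $\kappa=A[1/\varpi]/J$.

The rank one coarsening of $V$ defines a point $\sep(x)\in Y^\an$. The map $\sep:\la Y\ra\to Y^\an$ is continuous, surjective, and functorial in $Y$, and each of its fibers is the closure of a single point \cite[Chapter II]{FK}.

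\begin{lem}\label{lem:sep}
The map $\sep^*:H^k(Y^\an,\ZZ)\to H^k(\la Y\ra,\ZZ)$ is an isomorphism.
\end{lem}

\begin{proof}
The map $\sep$ is closed, since $\la Y\ra$ is quasicompact and $Y^\an$ is Hausdorff. A fiber is closed and stable under generization, so it is the intersection of its quasicompact open neighborhoods. Hence the stalks of $R^i\sep_*\ZZ$ are the cohomology groups of the fibers. The fibers are irreducible, so constant sheaves on them are flasque.
\end{proof}

\subsection{The sheaf $\cK$}\label{par:sheaf}
A quasicompact open $U\subset\fY$ is the preimage of an open $U_\cY\subset\cY$ for all sufficiently large models $\cY$. By Zariski descent, the rules
\[
\mathbf K(U)=\colim_\cY\KH(U_\cY),\qquad
\mathbf K_\eta(U)=\KH(U\cap Y),\qquad
\mathbf K_s(U)=\colim_\cY\KH(U_\cY\otimes R/\varpi)
\]
define sheaves of spectra on $\fY$. Let $\cK_Y$ be the pushout of
\[
\mathbf K_\eta\longleftarrow\mathbf K\longrightarrow\mathbf K_s .
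\]
It vanishes on $Y$, so we regard it as a sheaf on $\la Y\ra$. Put
\[
\cK^k(Y)=\pi_{-k}\Gamma(\la Y\ra,\cK_Y).
\]
The sheaves and the groups are contravariant in $Y$. Tensoring with vector bundles on a model $\cY$ acts on the whole diagram, and makes $\cK^k(Y)$ a module over the Grothendieck ring of $\cY$, compatibly with pullback.

\begin{prop}\label{prop:pbf}
Let $\cW$ be a vector bundle of rank $w$ on a model $\cY$, with generic fiber $W$. Let $h$ be the tautological line subbundle on the bundle of lines $\PP(\cW)$. Then every element of $\cK^k(\PP(W))$ has a unique expression $\sum_{a=0}^{w-1}h^a\gamma_a$ with $\gamma_a\in\cK^k(Y)$. In particular,
\[
\cK^k(\PP^M\times Y)=\cK^k(Y)[h]/(1-h)^{M+1}.
\]
\end{prop}

\begin{proof}
The spectrum $\Gamma(\la Y\ra,\cK_Y)$ is the filtered colimit, over models $\cY$, of the pushouts of
\[
\KH(Y)\longleftarrow\KH(\cY)\longrightarrow\KH(\cY_0).
\]
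By \S\ref{par:KH}(3) all transition maps are equivalences, so any one model computes it. Use the model $\cY$ for $Y$ and the model $\PP(\cW)$ for $\PP(W)$, and apply the projective bundle formula to each of the three terms.
\end{proof}

\begin{prop}\label{prop:rank}
The homotopy sheaves $\pi_i\cK_Y$ vanish for $i<0$, and the unit induces an isomorphism $\ZZ\cong\pi_0\cK_Y$. Truncation therefore defines natural maps
\[
\rho:\cK^k(Y)\longrightarrow H^k(\la Y\ra,\ZZ)=H^k(Y^\an,\ZZ),
\]
and $\rho(\cL\gamma)=\rho(\gamma)$ for every line bundle $\cL$ on a model of $Y$.
\end{prop}

\begin{proof}
We use the notation of \S\ref{par:models}. The stalk at $x$ is the pushout of
\[
\KH(A[1/\varpi])\longleftarrow\KH(A)\longrightarrow\KH(A/\varpi).
\]
Since $A/\varpi=V/\varpi$, property \S\ref{par:KH}(2) for $A\to A[1/\varpi]$ and $J$ identifies it with the pushout of
\[
\KH(\kappa)\longleftarrow\KH(V)\longrightarrow\KH(V/\varpi).
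\]
The rings $\kappa$, $V$, and $(V/\varpi)_{\mathrm{red}}$ are valuation rings. By \S\ref{par:KH}(1) and (4), all three spectra are connective, with $\pi_0=\ZZ$ generated by the unit. The same is then true of the pushout. Finally, $\cL$ is locally trivial, so it acts as the identity on the sheaf $\pi_0\cK_Y$.
\end{proof}

\subsection{Products with supports}\label{par:product}
Let $Z\subset Y$ be a closed subscheme, let $E$ be a perfect complex on $Y$ that is acyclic off $Z$, and let $\beta\in\pi^k(Z^\an)$. We define an element $\beta\cdot E\in\cK^k(Y)$.

Put $Z^\flat=\sep^{-1}(Z^\an)$. If $x\in\la Y\ra$ is not in $Z^\flat$, then the ideal of $Z$ generates the unit ideal in $A[1/\varpi]$, so a neighborhood of $x$ in $\fY$ misses $Z$. Thus $Z\cup Z^\flat$ is closed in $\fY$. The spectrum of sections of $\mathbf K_\eta$ supported on this set is the fiber of $\KH(Y)\to\KH(Y\smallsetminus Z)$. So $E$ gives a section of $\cK_Y$ with support in $Z^\flat$, or equivalently a map
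\[
[E]:\Sph_{Z^\flat}\longrightarrow\cK_Y,
\]
where $\Sph_{Z^\flat}$ is the pushforward of the constant sheaf on $Z^\flat$. The class $\sep^*\beta$ is a map $\Sph\to\Sph_{Z^\flat}[k]$. We let $\beta\cdot E$ be the composite $\Sph\to\cK_Y[k]$.

The following properties are immediate from the construction.
\begin{enumerate}
\item For a morphism $g:Y'\to Y$ we have $g^*(\beta\cdot E)=g^*\beta\cdot Lg^*E$, where the right side is formed with $Z'=g^{-1}(Z)$.
\item If $Z=Y$, then $\beta\cdot E$ depends only on the class of $E$ in $\KH_0(Y)$ and is additive in that class. For a line bundle $\cL$ on a model, $\beta\cdot\cL|_Y=\cL(\beta\cdot\cO_Y)$.
\item If $Z=Y$, then $\rho(\beta\cdot\cO_Y)$ is the Hurewicz image of $\beta$.
\end{enumerate}

\section{Quasimaps and the vanishing of cohomology}\label{sec:quasimaps}

We now prove the main step, still assuming that $K$ is nontrivially valued.

\begin{thm}\label{thm:acyclic}
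If $X\subset\PP^N_K$ has low degree, then $X^\an$ is nonempty and its reduced integral cohomology vanishes.
\end{thm}

\subsection{The setup}\label{par:setup}
Fix positive integers $e$ and $M$, to be chosen later. Write $\PP^N=\PP(V)$ with $V=K^{N+1}$, and let $\lambda\subset V\otimes\cO_X$ be the tautological line bundle on $X$. Let $B=\PP^M$, with tautological line bundle $q$. The auxiliary space $B$ serves as a finite approximation to the classifying space of the group of rotations $z\mapsto qz$. On $X\times B$, put
\[
W=\lambda\oplus\bigoplus_{j=1}^eV\otimes q^{-j},\qquad P=\PP(W),
\]
and let $h$ be the tautological line bundle on $P$. We use the standard models of $\PP(V)$ and $B$, and the closure of $X$ in $\PP^N_R$. All of these bundles extend to them in the evident way.

The inclusion $h\subset W$ gives sections $v_j$ of $V\otimes h^{-1}q^{-j}$ for $0\leq j\leq e$, with $v_0$ taking values in $\lambda\otimes h^{-1}$. We think of a point of $P$ as a nonzero polynomial
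\[
f(z)=v_0+v_1z+\dots+v_ez^e,
\]
taken up to scaling, whose constant term is a multiple of a given point of $X$. Expand
\[
F_i(f(z))=\sum_{m=0}^{d_ie}F_{i,m}\,z^m .
\]
Then $F_{i,m}$ is a section of $h^{-d_i}q^{-m}$, and $F_{i,0}=F_i(v_0)=0$. Let $Z\subset P$ be the zero scheme of the remaining sections, and let $E$ be their Koszul complex:
\[
E=\bigotimes_{i=1}^r\ \bigotimes_{m=1}^{d_ie}\Big[h^{d_i}q^m\xrightarrow{\ F_{i,m}\ }\cO_P\Big].
\]
It is perfect, and acyclic off $Z$.

The summands of $W$ define closed subschemes $P_0,\dots,P_e$ of $P$.
\begin{itemize}
\item On $P_0=\PP(\lambda)=X\times B$ we have $h=\lambda$ and $f=v_0$. All $F_{i,m}$ vanish there, so $P_0\subset Z$.
\item For $j\geq1$, on $P_j=\PP(V\otimes q^{-j})=\PP(V)\times X\times B$ we have $f=v_jz^j$ and $h=tq^{-j}$, where $t$ is the tautological bundle of $\PP(V)$. The section $F_{i,m}$ restricts to $F_i(v_j)$ if $m=jd_i$, and to zero otherwise.
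\end{itemize}
Hence $Z\cap P_j=X\times X\times B$ for $j\geq 1$. Moreover, $E|_{P_j}$ is the pullback of a complex $E_j$ on $\PP(V)\times B$ that is acyclic off $X\times B$. This independence of the middle factor is the reason for working with the Koszul complex.

\begin{lem}[Evaluation at the Gauss point]\label{lem:gauss}
There is a continuous map $\ev:Z^\an\to X^\an$ which restricts to the projection to $X^\an$ on $P_0^\an$, and to the first projection on $(Z\cap P_j)^\an=(X\times X\times B)^\an$ for $j\geq1$.
\end{lem}

\begin{proof}
Let $\xi\in Z^\an$. Trivialize $h$ at $\xi$ arbitrarily, and trivialize $q$ by a vector of norm one for the standard metric. Then $f$ becomes a nonzero element of $V\otimes\cH(\xi)[z]$ satisfying $F_i(f)=0$ for all $i$. It is thus a point of $X$ over the field $\cH(\xi)(z)$. Give this field the Gauss norm $\|\sum a_mz^m\|=\max|a_m|$, and let $\ev(\xi)$ be the resulting point of $X^\an$. A different trivialization of $h$ rescales $f$, and a different trivialization of $q$ multiplies $z$ by an element of absolute value one. Neither changes $\ev(\xi)$.

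The space $B^\an$ is covered by the finitely many closed sets on which a given homogeneous coordinate has maximal absolute value. Over each of them $q$ has a standard generator of norm one. For a form $G$ on $V$, the function $\xi\mapsto\|G(f)\|/\|f\|^{\deg G}$ is continuous there, being a ratio of maxima of absolute values of polynomials in the $v_j$, with nonvanishing denominator. The topology of $(\PP^N)^\an$ is defined by the functions $|G(x)|/\max_a|x_a|^{\deg G}$, so $\ev$ is continuous. If $f=v_jz^j$, then $\ev(\xi)$ is the point defined by $v_j$, which gives the stated restrictions.
\end{proof}

\subsection{Orders of vanishing modulo $\ell$}\label{par:orders}
Let $\ell$ be a prime, let $O=\FF_\ell[[u]]$, and put $q=1-u\in O^\times$. If $\ell^b$ is the largest power of $\ell$ dividing $m$, then $\ord_u(1-q^{\pm m})=\ell^b$. Put
\[
\sigma(n)=\sum_{m=1}^n\ord_u(1-q^m).
\]

\begin{lem}\label{lem:pole}
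If $\sum d_i\leq N$ and $e$ is a sufficiently large power of $\ell$, then
\[
\sum_{i=1}^r\sigma(d_ie)<(N+1)\,\sigma(e).
\]
\end{lem}

\begin{proof}
Let $e=\ell^s$. For each $b<s$, exactly $d(\ell^{s-b}-\ell^{s-b-1})$ of the integers $1,\dots,de$ are divisible by $\ell^b$ and not by $\ell^{b+1}$. The multiples of $e$ contribute $e\,\sigma(d)$ to $\sigma(de)$. Therefore
\[
\sigma(de)/e=d\,s\,(1-1/\ell)+\sigma(d).
\]
After division by $e$, both sides of the inequality are affine functions of $s$, and the right side has the larger slope.
\end{proof}

\begin{lem}\label{lem:divide}
Fix $\ell$, $e$, and $N$. If $M$ is sufficiently large and $G\in O[h]$ lies in the ideal $\big((h-q^{-j})^{N+1},u^{M+1}\big)$ for each $j=1,\dots,e$, then
\[
\ord_uG(1)\geq(N+1)\,\sigma(e).
\]
\end{lem}

\begin{proof}
Let $\Pi=\prod_{j=1}^e(h-q^{-j})^{N+1}$, so that $\ord_u\Pi(1)=(N+1)\sigma(e)$. The elements $q^{-j}$ of $O$ are distinct. Hence
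\[
O[h]/(\Pi)\longrightarrow\bigoplus_{j=1}^eO[h]/\big((h-q^{-j})^{N+1}\big)
\]
is an injection of free $O$-modules of the same finite rank. Its cokernel is killed by some power $u^c$, independent of $M$. The image of $G$ on the right is divisible by $u^{M+1}$, so the class of $G$ on the left is divisible by $u^{M+1-c}$. Thus $G\in(\Pi,u^{M+1-c})$, and it suffices to take $M+1\geq c+(N+1)\sigma(e)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acyclic}]
Since $r\leq N$, the scheme $X$ is nonempty. Choose a homotopy equivalence from $X^\an$ to a finite complex $\Sigma$. Suppose that the reduced cohomology is nonzero, and let $k\geq0$ be the largest degree in which it is nonzero. The group $H^k(X^\an,\ZZ)$ is finitely generated. So there are a prime $\ell$ and a surjection
\[
\chi:H^k(X^\an,\ZZ)\longrightarrow\FF_\ell
\]
that kills the image of $H^k(\mathrm{point},\ZZ)$. By the universal coefficient theorem, $\Sigma$ has no cohomology above degree $k$ with any constant coefficients. The Atiyah--Hirzebruch spectral sequence then shows that $\pi^k(\Sigma)\to H^k(\Sigma,\ZZ)$ is surjective. We may therefore choose $\alpha\in\pi^k(X^\an)$ whose Hurewicz image is sent to $1$ by $\chi$.

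Choose $e$ as in Lemma~\ref{lem:pole}. Then choose $M$ as in Lemma~\ref{lem:divide}, with $M+1\geq(N+1)\sigma(e)$. By Proposition~\ref{prop:pbf} we have $\cK^k(X\times B)=\cK^k(X)[q]/(1-q)^{M+1}$, so $\chi\circ\rho$ extends to a $\ZZ[q]$-linear map
\[
\theta:\cK^k(X\times B)\longrightarrow O/u^{M+1}.
\]
By Proposition~\ref{prop:rank} and \S\ref{par:product}(3), this map satisfies
\begin{equation}\label{eq:theta}
\theta(\lambda\gamma)=\theta(\gamma),\qquad
\theta(\alpha\cdot\cO)=1,\qquad
\theta\big(\text{image of }\cK^k(B)\big)=0 .
\end{equation}
For the last equality, note that the image of $\cK^k(B)$ consists of polynomials in $q$ with coefficients pulled back from $\cK^k(\Spec K)$.

Put $\beta=\ev^*\alpha\in\pi^k(Z^\an)$. Using Proposition~\ref{prop:pbf} again, write
\[
\beta\cdot E=\sum_ah^a\gamma_a\in\cK^k(P),\qquad\gamma_a\in\cK^k(X\times B).
\]
Let $G\in O[h]$ be a lift of $\sum_a\theta(\gamma_a)h^a$. We restrict this identity to each $P_j$, using \S\ref{par:product}(1).

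On $P_0$, the class $\beta$ is the pullback of $\alpha$ and the differentials of $E$ vanish. By \S\ref{par:product}(2),
\[
\sum_a\lambda^a\gamma_a=\prod_{i=1}^r\prod_{m=1}^{d_ie}(1-\lambda^{d_i}q^m)\,(\alpha\cdot\cO).
\]
Applying $\theta$ and \eqref{eq:theta} gives
\begin{equation}\label{eq:P0}
G(1)\equiv\prod_{i=1}^r\prod_{m=1}^{d_ie}(1-q^m)\pmod{u^{M+1}}.
\end{equation}

Now let $j\geq1$. By \S\ref{par:setup} and Lemma~\ref{lem:gauss}, the restrictions of both $E$ and $\beta$ to $P_j$ are pulled back along the projection $\PP(V)\times X\times B\to\PP(V)\times B$. So $(\beta\cdot E)|_{P_j}$ is the pullback of $\alpha\cdot E_j\in\cK^k(\PP(V)\times B)$. In other words, the element
\[
\sum_at^aq^{-ja}\gamma_a\in\cK^k(X\times B)[t]/(1-t)^{N+1}
\]
has all of its coefficients in the image of $\cK^k(B)$. Applying $\theta$, we find that $G(tq^{-j})$ lies in the ideal $\big((1-t)^{N+1},u^{M+1}\big)$. Equivalently,
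\[
G\in\big((h-q^{-j})^{N+1},u^{M+1}\big).
\]

Lemma~\ref{lem:divide} now gives $\ord_uG(1)\geq(N+1)\sigma(e)$. By \eqref{eq:P0} and the choice of $M$, it follows that $\sum_i\sigma(d_ie)\geq(N+1)\sigma(e)$. This contradicts Lemma~\ref{lem:pole}.
\end{proof}

\begin{rem}
The degree $e$ has to depend on the prime. Already for a plane conic and $\ell=2$, the choice $e=1$ gives $\sigma(2)=3=3\sigma(1)$ and no contradiction, while $e=2$ gives $\sigma(4)=8<9=3\sigma(2)$.
\end{rem}

\section{The fundamental group}\label{sec:pi1}

It remains to prove that $X^\an$ is simply connected. We treat smooth complete intersections by a classical argument with rational curves, and then specialize. Until the proof of Theorem~\ref{thm:main}, the field $K$ is nontrivially valued.

\begin{lem}\label{lem:descent}
Let $X$ have low degree, and let $C$ be the completed algebraic closure of $K$. If $X_C^\an$ is simply connected, then so is $X^\an$.
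\end{lem}

\begin{proof}
By Theorem~\ref{thm:acyclic}, the space $X_L^\an$ is connected and acyclic for every finite extension $L/K$. Let $\Gamma=\pi_1(X^\an)$. The universal covering of $X^\an$ becomes trivial over $X_C^\an$. By \S\ref{par:an}(3) and compactness, it is already trivial over $X_L^\an$ for some finite Galois $L/K$. It is therefore of the form $(X_L^\an\times\Gamma)/\Gal(L/K)$ for a homomorphism $\phi:\Gal(L/K)\to\Gamma$. This homomorphism is surjective because the covering is connected.

Suppose that $\phi(\gamma)\neq1$, and let $L'$ be the fixed field of $\gamma$. Then $(X_L^\an\times\la\phi(\gamma)\ra)/\la\gamma\ra$ is a component of the pullback of the covering to $X_{L'}^\an$. It is a connected covering of $X_{L'}^\an$ with nontrivial cyclic group, which contradicts acyclicity. Hence $\Gamma$ is trivial.
\end{proof}

\begin{prop}\label{prop:smooth}
Let $X$ be a smooth complete intersection of low degree and of dimension $N-r\geq1$. Then $X^\an$ is simply connected.
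\end{prop}

\begin{proof}
By Lemma~\ref{lem:descent} we may assume that $K$ is algebraically closed. The variety $X$ is Fano, hence rationally chain connected in any characteristic \cite[Theorem V.2.13]{Kol}. Fix $x_0\in X(K)$. The field $K$ is uncountable and $\Hom(\PP^1,X)$ has countably many components. So there are an irreducible variety $Q$ and morphisms $c_1,\dots,c_s:\PP^1\times Q\to X$ with
\[
c_1(0,\cdot)=x_0,\qquad c_a(\infty,\cdot)=c_{a+1}(0,\cdot),
\]
such that $\mu=c_s(\infty,\cdot)$ is dominant. After cutting down and shrinking $Q$, we may assume that $\mu$ is finite and flat, of degree $\delta$, over a dense open $U\subset X$. In each fiber of $(\PP^1\times Q)^\an\to Q^\an$, the Gauss points of the discs centered at $0$ form a path from $0$ to $\infty$, and these paths vary continuously. Hence $\mu^\an:Q^\an\to X^\an$ is null-homotopic.

Let $\widetilde X\to X^\an$ be the universal covering, with its natural analytic structure. Its restriction $\widetilde U$ to $U^\an$ is connected by \S\ref{par:an}(2). The space $Q^\an\times_{U^\an}\widetilde U$ is finite and flat of degree $\delta$ over $\widetilde U$, so it has at most $\delta$ connected components. It is also a trivial covering of $Q^\an$. Therefore $\pi_1(X^\an)$ is finite.

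By GAGA, $\widetilde X$ is then the analytification of a finite \'etale covering of $X$. A smooth complete intersection of dimension at least two has no nontrivial connected finite \'etale covering \cite[Expos\'e XII, Corollaire 3.5]{SGA2}. In dimension one we have $X\cong\PP^1$, and the same holds.
\end{proof}

\begin{prop}\label{prop:simply}
If $X$ has low degree, then $X^\an$ is simply connected.
\end{prop}

\begin{proof}
Again we may assume that $K$ is algebraically closed. If $r=N$, then all $d_i$ equal $1$ and $X$ is a projective space, whose analytification is contractible. So suppose that $r<N$, and fix $x_0\in X(K)$. Let $S$ be the affine space of tuples $(G_1,\dots,G_r)$ of forms of degrees $d_i$ that vanish at $x_0$. Let $\mathcal X\subset\PP^N\times S$ be the universal zero scheme, with projection $p:\mathcal X\to S$ and with the section $\tau$ given by $x_0$. Then $X$ is the fiber over a point $s\in S(K)$. The fibers over a dense open $S^\circ\subset S$ are smooth of dimension $N-r$.

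We first check that $\mathcal X$ is normal. Over $\PP^N\smallsetminus\{x_0\}$ it is a vector bundle, of total dimension $\dim S+N-r$. The rest of $\mathcal X$ is $\tau(S)$, which has codimension $N-r\geq1$. So $\mathcal X$ is an irreducible complete intersection. Its singular points lie in the proper closed subset of $\tau(S)$ where the differentials of the $G_i$ at $x_0$ are dependent. They have codimension at least two, and Serre's criterion applies.

By \S\ref{par:coverings} and the properness of $p$, the universal covering of $X^\an$ extends to a $\pi_1(X^\an)$-torsor $\widetilde T$ over $T=p^{-1}(\Omega)$, for some connected open neighborhood $\Omega$ of $s$ in $S^\an$. Shrinking $\Omega$, we may assume that $\widetilde T$ is trivial along $\tau(\Omega)$. The fibers of $p$ are connected by Theorem~\ref{thm:acyclic}, so $T$ is connected. Every component of $\widetilde T$ surjects onto $T$, and so meets the connected covering of $X^\an$. Hence $\widetilde T$ is connected. By \S\ref{par:an}(2), it remains connected over $T^\circ=p^{-1}(\Omega^\circ)$, where $\Omega^\circ=\Omega\cap(S^\circ)^\an$.

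The fibers of $T^\circ\to\Omega^\circ$ are simply connected by Proposition~\ref{prop:smooth}, applied over the fields $\cH(y)$ for $y\in\Omega^\circ$. By Lemma~\ref{lem:proper}(1), the restriction of $\widetilde T$ to $T^\circ$ is pulled back from a torsor on $\Omega^\circ$. Restricting along $\tau$ shows that this torsor is trivial. Thus $\widetilde T|_{T^\circ}$ is both trivial and connected, and $\pi_1(X^\an)$ is the trivial group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $K$ is nontrivially valued, then $X^\an$ has the homotopy type of a finite complex that is acyclic by Theorem~\ref{thm:acyclic} and simply connected by Proposition~\ref{prop:simply}. So it is contractible.

If $K$ is trivially valued, let $K'=K(\!(t)\!)$ with $|t|=1/2$. The projection $X_{K'}^\an\to X^\an$ has a continuous section. It sends $x$ to the point at which a form $\sum_nG_nt^n$, with the $G_n$ defined over $K$, has absolute value $\max_n2^{-n}|G_n(x)|$. Thus $X^\an$ is a retract of a contractible space.
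\end{proof}

\section{Families, skeleta, and tropicalizations}\label{sec:applications}

We conclude by deducing the remaining statements of the introduction.

\begin{proof}[Proof of Corollary~\ref{cor:dual}]
The dual complex of a proper strictly semistable model is a strong deformation retract of $X^\an$ \cite[Theorem 5.2]{Ber99}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:families}]
The map $X^\an\to Y^\an$ is proper. Its fiber over $y$ is the analytification of a scheme of low degree over $\cH(y)$, which is contractible by Theorem~\ref{thm:main}. Now apply Lemma~\ref{lem:proper}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tubes}]
Let $T$ be the set in the statement. Let $S$ be the affine space of tuples $(G_1,\dots,G_r)$ of forms of degrees $d_i$. Let $D\subset S^\an$ be the closed polydisc on which the coefficients of $G_i$ have absolute value at most $\epsilon_i$. Consider the compact semialgebraic set $I\subset(\PP^N\times S)^\an$ of points over $D$ at which $F_i+G_i$ vanishes for all $i$. The fibers of $I\to D$ are contractible by Theorem~\ref{thm:main}, and $D$ is contractible. So $I$ is contractible by Lemma~\ref{lem:proper}(2).

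Now let $x\in(\PP^N)^\an$. After renumbering and rescaling the coordinates, we may assume that $x_0=1$ and $|x_a|\leq1$ for all $a$. The equation $F_i(x)+G_i(x)=0$ determines the coefficient of $x_0^{d_i}$ in $G_i$ from the other coefficients. When the others have absolute value at most $\epsilon_i$, this one does so exactly when $|F_i(x)|\leq\epsilon_i$. The fiber of $I$ over $x$ is therefore a closed polydisc over $\cH(x)$ if $x\in T$, and is empty otherwise. By Lemma~\ref{lem:proper}(2), the map $I\to T$ is a homotopy equivalence.
\end{proof}

\subsection{Faithful tropicalization}
A closed embedding of $X$ in a toric variety determines an extended tropicalization map $\trop:X^\an\to\Trop(X)$; see \cite[\S4]{BPR}. Continuous sections of this map over subsets of tropical multiplicity one are constructed in \cite[Theorem 1.4]{BPR} for curves, and under suitable hypotheses in \cite{GRW} in higher dimensions.

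\begin{cor}\label{cor:trop}
Let $X$ have low degree in $\PP^N$, and fix any closed embedding of $X$ in a toric variety. If $\trop$ has a continuous section over a subset $\Gamma\subset\Trop(X)$, then the inclusion $\Gamma\to\Trop(X)$ is null-homotopic. In particular, if $\trop$ has a continuous section over all of $\Trop(X)$, then $\Trop(X)$ is contractible.
\end{cor}

\begin{proof}
The inclusion factors through the contractible space $X^\an$.
\end{proof}

\end{document}
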